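\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\mathrm k}
\newcommand{\tk}{\widetilde{\mathrm k}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\uInd}{{}^{\mathrm u}\mathrm{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oC}{\operatorname{C}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\od}{\mathrm d}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CZ}{\mathcal Z}
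\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Unbalanced period relations]{Unbalanced period relations for Rankin-Selberg convolutions for $\GL(n)\times\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ and $\Sigma$ be regular algebraic cuspidal representations of $\GL(n)$, $n\geq 3$, and $\GL(2)$ over an arbitrary number field, and suppose that the weight of $\Sigma$ dominates that of $\Pi$. We show that the critical values of the partial Rankin-Selberg L-function of $\Pi\times\Sigma$ are algebraic multiples of a product of $n$ Whittaker periods of $\Sigma$, with a reciprocity law. The weight of $\Pi$ need not be regular, and no self-duality or non-vanishing hypothesis is made.
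\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The conjectures of Deligne \cite{D} and Blasius \cite{B} predict the transcendental part of every critical value of a Rankin-Selberg L-function. The prediction depends on the relative position of the two weights. For $\GL(n)\times \GL(n-1)$ with balanced weights, Li, Liu and Sun \cite{LLS} proved the period relations over every number field. In other positions, the usual strategy is to return to the balanced case by adding auxiliary representations, and then to divide by the L-values that they introduce. If one of the given weights is not regular, as happens for trivial coefficients, then some of the auxiliary values are central and may vanish.

In this article we treat one unbalanced position, for $\GL(n)\times\GL(2)$, by a method that uses no auxiliary L-value. It therefore applies over every number field, and to every $\Pi$ on $\GL(n)$.

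\subsection{Whittaker periods}
We follow the notation of \cite{LLS}. Let $\rk$ be a number field of degree $d$, with $r$ archimedean places and adele ring $\A=\rk_\infty\times \A_f$. The letter $\iota$ runs over the embeddings $\rk\to\C$. Write $\tk\subset \C$ for the field generated by $\sqrt{-1}$ and all the $\iota(\rk)$. A \emph{sign} is a character of $\pi_0(\rk_\infty^\times)$, and $\sgn$ is the sign that is nontrivial at each real place.

Let $\Pi$ and $\Sigma$ be regular algebraic cuspidal automorphic representations of $\GL_n(\A)$ and $\GL_2(\A)$, with coefficient systems $F_\mu$ and $F_\nu$. Thus $\Pi_\infty\otimes F_\mu^\vee$ and $\Sigma_\infty\otimes F_\nu^\vee$ have nonzero cohomology, where
\[
\mu^\iota=(\mu_1^\iota\geq\dots\geq\mu_n^\iota),\qquad \nu^\iota=(\nu_1^\iota\geq \nu_2^\iota).
\]
Their rationality fields $\Q(\Pi)$, $\Q(\Sigma)$ are number fields, and their conjugates ${}^\sigma\Pi$, ${}^\sigma\Sigma$ under $\sigma\in\Aut(\C)$ are again cuspidal and regular algebraic \cite{Clo}. Let $\CG(\omega_\Pi)$ be the Gauss sum of the central character of $\Pi$, as in \cite[Section 7.3]{LLS}.

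For each sign $\varepsilon$ we have the canonical Whittaker periods $\Omega_\varepsilon({}^\sigma\Sigma)\in\C^\times$ of \cite[Definition 6.5]{LLS}. These are the periods of Shimura and Hida, normalized for the completed standard L-function of $\Sigma$. The Whittaker periods of $\Pi$ will play no role.

\subsection{Period relations}
We call $j\in\Z$ a \emph{dominant place} if
\begin{equation}\label{dom}
-\nu_1^\iota\leq \mu_n^\iota+j\qquad\text{and}\qquad \mu_1^\iota+j+n-1\leq-\nu_2^\iota\qquad\text{for all }\iota .
\end{equation}
We say that $\Sigma$ \emph{dominates} $\Pi$ if there is such a $j$. In that case the formulas for the archimedean L-factors show that the critical places of $\Pi\times\Sigma$ are exactly the numbers $\frac n2+j$ with $j$ dominant. For example, a representation $\Pi$ with trivial coefficient system is dominated by every $\Sigma$ of parallel weight at least $n+1$.

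Let $S$ be a nonempty finite set of finite places that contains those at which $\rk$, $\Pi$ or $\Sigma$ is ramified. Write $\oL^S(s,\Pi\times\Sigma)$ for the completed L-function with the factors at $S$ removed. The archimedean factors are retained. If $n$ is odd, let $\varepsilon$ be the central character of $\Pi_\infty\otimes F_\mu^\vee$. If $n$ is even, let $\varepsilon$ be any sign.

\begin{thm}\label{main}
Suppose that $n\geq3$ and that $j$ is a dominant place. Then
\[
\CL(\Pi,\Sigma,j):=\frac{\oL^S(\frac n2+j,\Pi\times\Sigma)}{\CG(\omega_\Pi)\cdot\prod_{i=0}^{n-1}\Omega_{\varepsilon\cdot\sgn^{i+j}}(\Sigma)}\ \in\ \tk\,\Q(\Pi)\,\Q(\Sigma).
\]
For every $\sigma\in\Aut(\C/\tk)$,
\begin{equation}\label{recip}
\sigma\big(\CL(\Pi,\Sigma,j)\big)=\CL({}^\sigma\Pi,{}^\sigma\Sigma,j).
\end{equation}
For an arbitrary $\sigma\in\Aut(\C)$, the equality \eqref{recip} holds up to a factor in $\tk^\times$. In particular, the vanishing of $\oL^S(\frac n2+j,\Pi\times\Sigma)$ is invariant under $\Aut(\C)$.
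\end{thm}

\begin{rmk}
The inverses of the omitted Euler factors are $\Aut(\C)$-equivariant, by the argument of \cite[Lemma 4.6]{Clo}. Hence the theorem holds for the full completed L-function whenever these factors are finite at $\frac n2+j$. This is always so to the right of the center \cite{JS}. It is so at the center if $\Pi_v$ and $\Sigma_v$ are essentially tempered for $v\in S$.
\end{rmk}

The denominator is the one that Deligne's conjecture leads us to expect. Indeed, for a motive $M$ dominated by a motive $N$ of rank two, one has $c^+(M\otimes N)=\delta(M)\,c^+(N)^{d^+(M)}c^-(N)^{d^-(M)}$ (see \cite{B, Y}).

The idea of the proof is to regard $\Pi$ as a character of $\GL(1)$ over a matrix algebra. The role of the modular form is then taken by the Speh representation $\Delta$ of $\GL_{2n}(\A)$ attached to $\Sigma$. We restrict a cohomology class of $\Delta$ of the lowest degree to $\GL(n)\times\GL(n)$, and pair it with classes of $\Pi$ and of a twist of $\Pi^\vee$. The result is the L-value times the Poincar\'e pairing of these two classes, which explains why no period of $\Pi$ occurs. Three facts make this work.
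\begin{itemize}
\item At infinity, the Speh class behaves like a Thom class of the diagonal. This reduces the archimedean period relation (Theorem \ref{arch}) to the case of $\GL(2)\times\GL(1)$.
\item The rationality of the Speh class can be read off from its constant term, which is a product of $n$ classes of $\Sigma$ (Proposition \ref{spehperiod}).
\item The Speh class does not have compact support. However, for suitable vectors at two finite places, the modular symbol closes up to a compact cycle (Proposition \ref{cycle}).
\end{itemize}

We now discuss earlier work. For $n=1,2$, results of this kind go back to Shimura \cite{Sh1, Sh2}, and over general number fields to Hida \cite{Hi}. For larger $n$, the closest results that we know of are the following.
\begin{itemize}
\item Furusawa and Morimoto \cite{FM} prove the algebraicity of unbalanced critical values for $\mathrm{SO}(V)\times\GL(2)$. Chen \cite{C} extends this to essentially self-dual $\Pi$ over $\Q$. He uses his cross-ratio formula, which requires sufficiently regular weights.
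\item Coherent cohomology applies to representations that come from Shimura varieties. See \cite{GHL} for conjugate self-dual representations over CM fields, and \cite{LR} for $\mathrm{GSp}(4)\times\GL(2)$.
\item Harder and Raghuram \cite{HR} treat the ratios of successive critical values in general position. Their method does not determine an individual value, and it does not apply when there is only one critical place.
\end{itemize}
The zeta integrals that we use are due to Ginzburg \cite{G} and to Kaplan (see \cite{CFK}), and their local theory is studied by Ito \cite{I}. Lemma \ref{fourier} is a global form of the transition between the Shalika and Zelevinsky models of Lapid and Mao \cite{LM}. That the lowest residual class is detected by its constant term is a theme of Rohlfs and Speh \cite{RS}. We include proofs of the forms of these facts that we need.

Theorem \ref{main} covers only a part of Blasius's conjecture. We prove nothing when the Hodge numbers of $\Sigma$ fall among those of $\Pi$, or when $\GL(2)$ is replaced by a larger group. We also do not determine the factor in $\tk^\times$ in the last part of the theorem.

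Section \ref{s2} concerns the cohomology of Speh representations, and Section \ref{s3} the archimedean period relation. In Section \ref{s4} we choose the non-archimedean test vectors and unfold the zeta integral. The rational structure on the Speh classes is determined in Section \ref{s5}, and the proof is completed in Section \ref{s6}.

\section{Speh representations and their cohomology}\label{s2}

Replacing $\Pi$ by $\Pi\otimes|\det|^j$, and $\varepsilon$ by $\varepsilon\cdot\sgn^j$, we assume from now on that $j=0$. We use the additive character $\psi$ of $\rk\backslash\A$ that is fixed in \cite[Section 6.2]{LLS}. Gothic letters denote complexified Lie algebras of groups of $\rk_\infty$-points, and $\uInd$ denotes unnormalized induction. For a subgroup $R$ of a general linear group, $K_R$ is the intersection of $R(\rk_\infty)$ with the standard maximal compact subgroup. We write $K_n$ for $K_{\GL_n}$ and $\g_n$ for the Lie algebra of $\GL_n$. The isotypic component for a sign $\varepsilon'$ is indicated by $[\varepsilon']$.

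\subsection{Speh representations}
Put $G=\GL_{2n}$, and write its elements in $n\times n$ blocks. Let $H=\GL_n\times\GL_n$ be the block diagonal subgroup, with elements $(h_1,h_2)$. Let $P=HN$ and $\bar P=H\bar N$ be the block upper and lower triangular subgroups, and put $\mathbf n(X)=\left[\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right]\in N$. Let $B=TU$ be the upper triangular Borel subgroup of $\GL_n$, with modulus character $\delta(t)=\prod_i|t_i|^{n+1-2i}$.

Let $e_1,\dots,e_n,f_1,\dots,f_n$ be the standard basis of $\rk^{2n}$. Denote by $Q=LU_Q$ the parabolic subgroup of type $(2,\dots,2)$ that is standard for the order $e_1,f_1,e_2,f_2,\dots$. It consists of the matrices whose four blocks are upper triangular. We have $L=\GL_2^n$ and $Q\cap H=B\times B$.

Let $\Delta$ be the residual representation of $G(\A)$ with cuspidal support
\[
\Sigma,\ \ \Sigma|\det|,\ \ \dots,\ \ \Sigma|\det|^{n-1}.
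\]
By \cite{MW1} it is irreducible, and the constant term along $Q$ gives an embedding
\begin{equation}\label{emb}
\Delta\hookrightarrow\uInd_{Q(\A)}^{G(\A)}\Sigma_L,\qquad \Sigma_L:=\bigotimes_{i=1}^n\Sigma|\det|^{n-i},
\end{equation}
which is a tensor product of local embeddings. In normalized notation the target is $\Sigma\times\Sigma|\det|\times\dots\times\Sigma|\det|^{n-1}$. At an archimedean place, $\Delta_v$ is its Langlands subrepresentation. If $\Sigma_v=\chi_1\times\chi_2$ is unramified, then $\Delta_v$ is the unramified constituent of
\begin{equation}\label{deg}
\big(\chi_1|\cdot|^{\frac{n-1}2}\circ{\det}_{\GL_n}\big)\times\big(\chi_2|\cdot|^{\frac{n-1}2}\circ{\det}_{\GL_n}\big).
\end{equation}

Let $\CZ=\otimes_v\CZ_v$ be the linear functional on $\Delta$ obtained by taking the constant term along $Q$, and then the Whittaker coefficient in each factor $\GL_2$. For $\varphi\in\Delta_v$ put
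\[
\CW_\varphi(l):=\CZ_v(l.\varphi)\cdot\prod_i|\det l_i|^{i-n},\qquad l=(l_i)\in L(\rk_v).
\]
This function lies in the $n$-th tensor power of the Whittaker model of $\Sigma_v$. We use the same notation over $\A_f$ and over $\rk_\infty$. Archimedean vectors are always taken to be $K$-finite.

Put $\eta=\omega_\Sigma|\cdot|^{n-1}$. Its infinity type is $\mathsf w^\iota=\nu_1^\iota+\nu_2^\iota+n-1$. Put also
\[
\Pi'=\Pi^\vee\otimes\eta^{-1},\qquad V=F_\mu,\qquad V'=F_\mu^\vee\otimes{\det}^{-\mathsf w},
\]
so that $V'$ is the coefficient system of $\Pi'$.

\subsection{A Kostant cocycle}
By \eqref{dom}, the weight
\[
\lambda^\iota=(\underbrace{\nu_1^\iota,\dots,\nu_1^\iota}_n,\ \underbrace{\nu_2^\iota+n-1,\dots,\nu_2^\iota+n-1}_n)
\]
is dominant. Put $E=F_\lambda^\vee$, and let $y\in E$ be a rational highest weight vector for the upper triangular Borel subgroup. Put $g_0=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]\in L(\rk)$.

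By the Littlewood-Richardson rule for a rectangle, \eqref{dom} says exactly that $V\boxtimes V'$ occurs in $E|_H$, and it then occurs once. Let $p:E\to V\boxtimes V'$ be an $H$-equivariant projection. The $H$-translates of $g_0y$ are multiples of the vectors $\left[\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right]y$ with $X$ invertible. These span $E$, so $p(g_0y)\neq0$. The diagonal $\GL_n$ acts on $g_0y$ by $\det^{-\mathsf w}$. We may thus normalize $p$ by
\[
p(g_0y)=\mathrm{id}\in F_\mu\otimes F_\mu^\vee .
\]
With this normalization, $p$ is compatible with the action of $\Aut(\C)$.

An element of $\mathfrak u_Q$ is a family of matrices $\left[\begin{smallmatrix}A^\iota&*\\C^\iota&D^\iota\end{smallmatrix}\right]$ with strictly upper triangular blocks. We regard the entries as linear forms on $\mathfrak u_Q$. The entries of $C$ correspond to the roots of $\mathfrak u_Q$ that are negative for the upper triangular Borel subgroup. By Kostant's theorem \cite{K}, the cochain
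\[
\mathbf c=\Big(\bigwedge_{\iota,\ i<k}C_{ik}^\iota\Big)\otimes y\ \in\ \oC^{dn(n-1)/2}(\mathfrak u_Q;E)
\]
is therefore a cocycle and a highest weight vector for $L$. The irreducible $L$-module $\CK$ that it generates occurs only once in the complex $\oC^*(\mathfrak u_Q;E)$. The weight of $\mathbf c$ on the $i$-th factor of $L$ is $(-\nu_2-n+i,\,-\nu_1-n+i)$. We fix an isomorphism
\begin{equation}\label{Kiso}
\CK\cong\bigotimes_{i=1}^n\big(F_\nu\otimes{\det}^{n-i}\big)^\vee
\end{equation}
defined over $\tk$. The lower left block of $g_0^{-1}(A,D)g_0$ is $D-A$. Hence
\begin{equation}\label{thom}
p(g_0\mathbf c)\big|_{\mathfrak u\oplus\mathfrak u}=\bigwedge_{\iota,\ i<k}\big(D_{ik}^\iota-A_{ik}^\iota\big)\otimes\mathrm{id}.
\end{equation}

\subsection{Cohomology in the lowest degree}
Put
\[
q=q_n:=\dim\GL_n(\rk_\infty)/K_n=\tfrac{dn(n-1)}2+rn .
\]
Let $\omega$ be a cocycle in $\oC^q(\g,K_G^0;\Delta_\infty\otimes E)$. Evaluation at $1$ in \eqref{emb} turns it into a cocycle $\omega(1)$ in
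\[
\oC^*(\mathfrak q,K_L^0;\Sigma_{L,\infty}\otimes E)=\oC^*\big(\mathfrak l,K_L^0;\Sigma_{L,\infty}\otimes \oC^*(\mathfrak u_Q;E)\big).
\]
The $L$-types other than $\CK$ contribute an acyclic direct summand, by Wigner's lemma. So $\omega(1)$ is cohomologous to its component
\[
\omega^L\in\oC^{rn}(\mathfrak l,K_L^0;\Sigma_{L,\infty}\otimes\CK).
\]

\begin{lem}\label{lowest}
The cohomology $\oH^i(\g,K_G^0;\Delta_\infty\otimes E)$ vanishes for $i<q$. For each sign $\varepsilon'$, the map $\omega\mapsto\omega^L$ induces an isomorphism of lines
\[
\oH^q(\g,K_G^0;\Delta_\infty\otimes E)[\varepsilon']\xrightarrow{\ \sim\ }\bigotimes_{i=1}^n\oH^r(\g_2,K_2^0;\Sigma_\infty\otimes F_\nu^\vee)[\varepsilon'\sgn^{n-i}].
\]
\end{lem}

\begin{proof}
Let $J$ be the archimedean part of the target of \eqref{emb}. With $J$ in place of $\Delta_\infty$, the isomorphism is Shapiro's lemma. It suffices to show that $J\otimes E$ has no cochains of degree less than $q$, and that its cochains of degree $q$ take values in $\Delta_\infty\otimes E$.

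We work at one place $v$. Let $q_v$ be $n(n+1)/2$ or $n^2$, according as $v$ is real or complex. Put $m_v=2+\sum_{\iota|v}(\nu_1^\iota-\nu_2^\iota)$. Choose $x\in\mathfrak k_{L,v}$ with eigenvalues $1$ and $-1$ on each plane $\la e_i,f_i\ra$. By Frobenius reciprocity and the description of the $K_2$-types of $\Sigma_v$, the element $x$ has an eigenvalue at least $nm_v$ on every $K$-type of $J_v$.

On $\mathfrak p_v=\g_v/\mathfrak k_v$ the eigenvalues of $x$ are $0,\pm2$, and $2$ has multiplicity $q_v$. On $E_v^\vee$ the largest eigenvalue is $n\sum_{\iota|v}(\nu_1^\iota-\nu_2^\iota-n+1)$, and it is simple. In both the real and the complex case,
\[
2q_v+n\sum_{\iota|v}(\nu_1^\iota-\nu_2^\iota-n+1)=nm_v.
\]
Thus $\wedge^i\mathfrak p_v\otimes E_v^\vee$ has no $K$-type in common with $J_v$ if $i<q_v$. If $i=q_v$, the only possible common $K$-type is generated by the line on which $x$ acts by $nm_v$. This is the minimal $K$-type of $J_v$. It has multiplicity one and lies in the Langlands subrepresentation \cite{V}.
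\end{proof}

Put $\varepsilon_i=\varepsilon\cdot\sgn^{i-1}$. Let $\kappa_i$ be the canonical generator of $\oH^r(\g_2,K_2^0;\Sigma_\infty\otimes F_\nu^\vee)[\varepsilon_i]$, defined in \cite[Section 6.1]{LLS}. By Lemma \ref{lowest}, there is a cocycle $\omega_\infty$ of degree $q$ and sign $\varepsilon\cdot\sgn^{n-1}$ such that
\begin{equation}\label{omega}
[\omega_\infty^L]=\kappa_1\otimes\dots\otimes\kappa_n .
\end{equation}

\section{Archimedean period relations}\label{s3}

\subsection{Reduction to principal series representations}
Let $b$ be the lowest degree in which $\Pi_\infty\otimes V^\vee$ has cohomology. The space $\oH^b(\g_n,K_n^0;\Pi_\infty\otimes V^\vee)[\varepsilon]$ is a line \cite[Lemma 3.14]{Clo}.

\begin{lem}\label{ps}
There is a character $\tau=(\tau_1,\dots,\tau_n)$ of $T(\rk_\infty)$, each $\tau_i$ being $\varepsilon$ times an algebraic character, and an embedding
\[
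\Pi_\infty\hookrightarrow I:=\uInd_{B(\rk_\infty)}^{\GL_n(\rk_\infty)}\tau
\]
that is injective on this line. Put $\tau_i'=\tau_i|\cdot|^{i-1}$. Then
\begin{equation}\label{Linf}
\prod_{i=1}^n\oL(\tfrac12+s,\Sigma_\infty\times\tau_i')=\oL(\tfrac n2+s,\Pi_\infty\times\Sigma_\infty).
\end{equation}
\end{lem}

\begin{proof}
At a complex place, $\Pi_v$ is itself such a principal series representation, and \eqref{Linf} is clear.

At a real place, $\Pi_v$ is obtained by unnormalized induction from cohomological relative discrete series representations $D_k$ of $\GL_2(\R)$, together with a character if $n$ is odd. By \cite[III.3.3]{BW}, the line in question is the tensor product of the $\varepsilon$-parts of the first cohomology of the $D_k$. Each $D_k$ embeds in a principal series representation $I_k$, with quotient an algebraic representation twisted by a sign. We are free to choose this sign different from $\varepsilon_v$. The $\varepsilon$-part of the first cohomology of $D_k$ then injects into that of $I_k$. Induction in stages gives $I$. Since $I\otimes V^\vee$ has cohomology of sign $\varepsilon$, Shapiro's lemma shows that $\tau$ has the stated form.

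Finally, we have
\[
\oL(s,D_{a_1,a_2}\times D_{b_1,b_2})=\Gamma_\C(s+a_1+b_1)\,\Gamma_\C(s+a_2+b_1)\quad\text{if }\ b_1-b_2>|a_1-a_2|.
\]
By \eqref{dom}, this inequality holds when the first factor is a block of $\Pi_v$ and the second is $\Sigma_v$. This gives \eqref{Linf}.
\end{proof}

Put $I'=\uInd(\tau^{-1}\delta\eta^{-1})$. It is paired with $I$ by
\[
\la f,f'\ra=\int_{K_n}f(k)f'(k)\eta(\det k)\,\od k ,
\]
where $K_n$ has volume $1$. The representation $\Pi'_\infty$ is a quotient of $I'$.

Let $\vol$ be the top degree form on $\g_n/\mathfrak k_n=\mathfrak b/\mathfrak k_T$ given by the real coordinates of $U(\rk_\infty)$ and the forms $\od\log|t_i|_v$. We use it to normalize the Haar measure on $\GL_n(\rk_\infty)$. The measure on $T(\rk_\infty)$ is normalized in the same way, with $K_T$ of volume $1$.

\subsection{The archimedean modular symbol}
For $\varphi\in\Delta_\infty$ and $\mathrm{Re}(s)$ large, define
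\begin{equation}\label{ell}
\begin{aligned}
\ell_{\infty,s}(\varphi)&=\int_{T(\rk_\infty)}\CZ_\infty((t,1).\varphi)\,\tau(t)\delta^{-1}(t)|\det t|^s\,\od t\\
&=\int_{T(\rk_\infty)}\CW_\varphi(t,1)\prod_i\tau_i'(t_i)|t_i|^s\,\od t .
\end{aligned}
\end{equation}
This is a finite sum of products of zeta integrals for $\GL(2)\times\GL(1)$. It continues meromorphically, and its quotient by \eqref{Linf} is entire.

\begin{thm}\label{arch}
The functional $\ell_{\infty,s}$ is holomorphic at $s=0$. There is a constant $c_\infty\in\tk^\times$, depending only on the archimedean data, with the following property. For all cocycles
\[
\alpha\in\oC^b(\g_n,K_n^0;I\otimes V^\vee),\qquad\beta\in\oC^{q-b}(\g_n,K_n^0;I'\otimes V'^\vee),
\]
we have the equality of top degree forms on $\g_n/\mathfrak k_n\oplus\g_n/\mathfrak k_n$
\[
\ell_{\infty,0}(p\,\omega_\infty)\wedge\big(\alpha(1)\boxtimes\beta(1)\big)=c_\infty\cdot\oL(\tfrac n2,\Pi_\infty\times\Sigma_\infty)\cdot\vol\boxtimes\big(\alpha(1)\wedge\beta(1)\big).
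\]
\end{thm}

\begin{proof}
Put $\mathfrak a=\mathfrak t/\mathfrak k_T$. By Kostant's theorem and Lemma \ref{ps}, the weight $\tau^{-1}$ of $\mathfrak t$ occurs exactly once in $\oH^*(\mathfrak u;V^\vee)$. It is represented by $A_\Phi\otimes u$. Here $u$ is an extremal weight vector, and $A_\Phi$ is the wedge of the coordinates $A_{ik}^\iota$ over a certain set $\Phi$ of indices. Let $\Phi'$ be the complementary set, and let $u'\in V'^\vee$ be the extremal weight vector dual to $u$. Up to coboundaries on $\mathfrak b$,
\[
\alpha(1)=a\wedge A_\Phi\otimes u,\qquad\beta(1)=a'\wedge D_{\Phi'}\otimes u',\qquad a,a'\in\wedge^*\mathfrak a^*.
\]

Define a linear functional $p_\Phi$ on $\CK$ as follows: restrict to $\mathfrak u\oplus\mathfrak u$, take the coefficient of $A_{\Phi'}\wedge D_\Phi$, apply $p$, and pair with $u\otimes u'$. It is defined over $\tk$, and \eqref{thom} gives
\[
p_\Phi(g_0\mathbf c)=\pm1.
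\]
So $p_\Phi$ is nonzero. It is a weight vector for $T\times T$, supported on the vectors on which the first copy of $\mathfrak t$ acts by $\tau\delta^{-1}$. Under \eqref{Kiso} it is thus a product $p_1\otimes\dots\otimes p_n$ of nonzero $\tk$-rational weight functionals on $F_\nu^\vee$, where $p_i$ is supported in the weight of $\tau_i'$. In particular, the infinity type of $\tau_i'$ is balanced with $\nu$, with $0$ as a balanced place. Hence each factor of \eqref{Linf} is finite at $s=0$, which proves the first assertion.

Under $B(\rk_\infty)\times B(\rk_\infty)$, the functional $\ell_{\infty,0}$ transforms by $\tau^{-1}\delta\boxtimes\tau\eta$. The left hand side of the theorem is therefore a wedge product of cocycles on $\mathfrak b\oplus\mathfrak b$, with values in $\delta\boxtimes\delta$. With these coefficients there are no nonzero coboundaries in the top degree. So both sides depend only on the cohomology classes of the factors. We may use the above representatives of $\alpha(1)$ and $\beta(1)$, and we may replace $\omega_\infty(1)$ by $\kappa_1\wedge\dots\wedge\kappa_n$. Only its $p_\Phi$-component then contributes.

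The class $\kappa_i$ is a product over $v|\infty$ of classes of degree one, represented by cocycles that vanish on the center. Apply to it $p_i$ and the zeta integral against $\tau_i'$, and restrict to the diagonal torus. The result has the form
\[
\lambda_i\bigwedge_{v|\infty}\big(\od\log|t_i|_v-\od\log|t_i'|_v\big),\qquad (t,t')\in T\times T.
\]
The number $\lambda_i$ is the unnormalized archimedean modular symbol for $\GL(2)\times\GL(1)$ at $\kappa_i$. The character $\tau_i'$ is $\varepsilon_i$ times an algebraic character, and $\kappa_i$ has sign $\varepsilon_i$. Hence \cite[Theorem 3.2]{LLS} and the definition of $\kappa_i$ give
\[
\lambda_i\in\tk^\times\cdot\oL(\tfrac12,\Sigma_\infty\times\tau_i').
\]
Lastly, on $\mathfrak a\oplus\mathfrak a$ we have
\[
\bigwedge_{i,v}\big(\od\log|t_i|_v-\od\log|t_i'|_v\big)\wedge(a\boxtimes a')=\pm\Big(\bigwedge_{i,v}\od\log|t_i|_v\Big)\boxtimes(a\wedge a').
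\]
The wedge of all the $A^\iota_{ik}$ is a $\tk^\times$-multiple of the Lebesgue form. The theorem now follows from \eqref{Linf}.
\end{proof}

\section{Zeta integrals and non-archimedean test vectors}\label{s4}

\subsection{Two Fourier coefficients}
Unipotent adelic groups carry their Tamagawa measures. For $\varphi\in\Delta$ and $\gamma\in\rk^{n\times n}$, put
\[
\varphi_\gamma(g)=\int_{\rk^{n\times n}\backslash\A^{n\times n}}\varphi(\mathbf n(X)g)\,\psi(-\operatorname{tr}\gamma X)\,\od X,\qquad\CS(\varphi)=\varphi_1(1).
\]
If $\gamma$ is invertible, then $\varphi_\gamma(g)=\CS((\gamma,1)g.\varphi)$.

\begin{lem}\label{fourier}
For all $\varphi\in\Delta$ and $h\in\GL_n(\A)$,
\[
\CS((h,h).\varphi)=\eta(\det h)\,\CS(\varphi)\qquad\text{and}\qquad\CZ(\varphi)=\int_{U(\A)}\CS((u,1).\varphi)\,\od u .
\]
The integral converges absolutely.
\end{lem}

\begin{proof}
Let $v$ be a finite place where $\Sigma$ is unramified. Only the open Bruhat cell contributes to the $(N,\psi\circ\operatorname{tr})$-coinvariants of \eqref{deg}. They thus form a line, on which $(h,h)$ acts by $\eta_v(\det h)$. So the first identity holds for $h\in\GL_n(\rk_v)$. It also holds for $h\in\GL_n(\rk)$, and hence for all $h$ by weak approximation.

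For the second identity, order the basis as $e_1,f_1,e_2,f_2,\dots$. Let $R_i$ and $R_i'$ be the groups of upper unipotent matrices whose off-diagonal entries lie in the row $e_i$ and in the row $f_i$ respectively. Then $\CZ(\varphi)$ is obtained by integrating successively over the adelic quotients of $R_1,R_1',R_2,R_2',\dots$, against $\psi^{-1}$ of the entries in the positions $(e_i,f_i)$.

After the integration over $R_1$, expand along $R_1'$. The Bernstein-Zelevinsky derivatives of \eqref{deg} of order at least three vanish, by the Leibniz rule \cite{BZ}. So no nontrivial character of $R_1'$ contributes, and the integration over $R_1'$ may be omitted. The second derivative of \eqref{deg} is again induced from two characters. The argument can therefore be repeated, and all the $R_i'$ may be omitted.

What remains is the integral of $\varphi(\mathbf n(X)(u,1))\psi(-\operatorname{tr}X)$, over upper triangular $X$ modulo rational points and over $u\in U(\rk)\backslash U(\A)$. The integral over $X$ equals
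\[
\sum_{\gamma\in U(\rk)}\varphi_\gamma((u,1))=\sum_{\gamma\in U(\rk)}\CS((\gamma u,1).\varphi).
\]
This is part of the Fourier series of a smooth function, so it converges absolutely and locally uniformly. Integrating over $u$ gives the result.
\end{proof}

\subsection{Test vectors}
For a finite place $v$ and $\phi\in C_c^\infty(\rk_v^{n\times n})$, write $\phi(Y)=\int\widehat\phi(X)\psi(\operatorname{tr}YX)\,\od X$. Let $[\phi]$ be the operator $\int\widehat\phi(X)\,\mathbf n(X)\,\od X$ on $\Delta_v$. Then
\begin{equation}\label{cut}
([\phi]\varphi)_\gamma(h_1,h_2)=\phi(h_{2,v}^{-1}\gamma h_{1,v})\cdot\varphi_\gamma(h_1,h_2).
\end{equation}
Fix a finite place $v_0\notin S$. Let $K_S=\prod_{v\in S}K_v$, where $K_v$ is an open subgroup of $\GL_n(\CO_v)$.

\begin{dfn}
Let $z\in\prod_{v\in S}\CO_v^\times$. A pure tensor $\varphi\in\Delta_f$ is a \emph{test vector of type $z$} if the following hold.
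\begin{itemize}
\item For $v\in S$, the vector $\varphi_v$ is fixed by $(K_v,1)$ and by $[1_{z_vK_v}]$.
\item The vector $\varphi_{v_0}$ is fixed by $H(\CO_{v_0})$, and its image in the Jacquet module along $\bar N$ is zero.
\item The other components are spherical.
\end{itemize}
\end{dfn}

For a finite place $v\notin S$, choose an unramified character $\tau_v$ of $T(\rk_v)$ such that $\Pi_v$ is the spherical constituent of $\uInd\,\tau_v$. Define $\ell_{v,s}$ as in \eqref{ell}, with $T(\CO_v)$ of volume $1$. The characters $\tau'_{v,i}|\cdot|^{(1-n)/2}$ are the Satake parameters of $\Pi_v$. Hence $\ell_{v,s}$ takes the value $\oL(\frac n2+s,\Pi_v\times\Sigma_v)$ on the spherical vector with $\CW(1)=1$. On any other vector, its value is this L-factor times a Laurent polynomial in $\mathrm N(v)^{-s}$.

For a test vector $\varphi$ of type $z$ we may thus write
\begin{equation}\label{Lambda}
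\int_{T(\A_f^S)}\CW_\varphi(zt,1)\prod_i\tau_i'(t_i)|t_i|^s\,\od t=\Lambda(s,\varphi)\prod_{v\notin S,\ v\nmid\infty}\oL(\tfrac n2+s,\Pi_v\times\Sigma_v),
\end{equation}
where $\Lambda(s,\varphi)$ is a Laurent polynomial in $\mathrm N(v_0)^{-s}$. Put $\Lambda(\varphi)=\Lambda(0,\varphi)$.

\begin{lem}\label{test}
If $K_S$ is small enough, there is a test vector $\varphi$ of type $1$ with $\Lambda(\varphi)\neq0$.
\end{lem}

\begin{proof}
Since $\CZ\neq0$, Lemma \ref{fourier} provides a pure tensor $\varphi^0\in\Delta$ such that
\[
\int_{U(\A^S)}\CS((u,1).\varphi^0)\,\od u\neq0.
\]
Here $\A^S$ includes the archimedean places. Take $K_S$ so small that $(K_S,1)$ fixes $\varphi^0$, and put $\varphi_S=[1_{K_S}]\varphi^0_S$. By \eqref{cut} and Lemma \ref{fourier}, $\CZ([1_{K_S}]\varphi^0)$ is the displayed integral times the volume of $U(\rk_S)\cap K_S$. Hence $\CZ_S(\varphi_S)\neq0$, and the first condition of the definition holds.

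Now let $v=v_0$. Let $\ell$ be the value at $s=0$ of $\oL(\frac n2+s,\Pi_v\times\Sigma_v)^{-1}\ell_{v,s}$, composed with averaging over $H(\CO_v)$. It is nonzero on the spherical vector. It is an eigenvector for the spherical Hecke algebra of $H(\rk_v)$, and on the first factor its eigenvalues are those of $\Pi_v^\vee$. We must show that $\ell$ does not factor through the Jacquet module along $\bar N$.

Suppose that it does. Then, up to a common twist, the $n$ Satake parameters of $\Pi_v^\vee$ are among those of $\Delta_v$. The latter form two strings $\chi_1|\cdot|^i$ and $\chi_2|\cdot|^i$, with $0\leq i<n$. As $n\geq3$, two parameters of $\Pi_v^\vee$ lie in the same string, so their ratio is a nontrivial integral power of $\mathrm N(v)$. This contradicts the bound of Jacquet and Shalika \cite{JS}, by which all such ratios have absolute value less than $\mathrm N(v)$.
\end{proof}

\subsection{The global zeta integral}
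Let $\varphi=\varphi_\infty\otimes\varphi_f$, where $\varphi_f$ is a test vector of type $z$. By \eqref{cut}, $\varphi_\gamma$ vanishes on $P(\A)$ for all singular $\gamma$. The constant term of $\varphi$ along $\bar N$ vanishes on $\bar P(\A)$, by the condition at $v_0$.

Let $\GL_n(\A)^1$ be the kernel of $|\det|$, and embed $\R_+^\times$ diagonally in the center of $\GL_n(\rk_\infty)$. Since $\varphi$ has uniform moderate growth, integration by parts along $N$ and $\bar N$ gives the following estimate (compare \cite[I.2.10]{MW2}). For each $M$ there is an $M'$ such that
\begin{equation}\label{decay}
|\varphi(th_1,h_2)|\ll(\|h_1\|\,\|h_2\|)^{M'}\max(t,t^{-1})^{-M}\qquad(h_1,h_2\in\GL_n(\A)^1,\ t>0).
\end{equation}
In the same way, $\varphi(g\cdot(t,1))$ decreases rapidly as $t\to\infty$ for $g$ in a compact subset of $P(\A)$, and as $t\to0$ for $g$ in a compact subset of $\bar P(\A)$.

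Give $\GL_n(\CO_v)$ volume $1$ at all finite places, and give $\GL_n(\A)^1$ the quotient measure by $\od\log|\det|$. For cusp forms $f\in\Pi$ and $f'\in\Pi'$, define
\[
\la f,f'\ra=\int_{\GL_n(\rk)\backslash\GL_n(\A)^1}f(h)f'(h)\eta(\det h)\,\od h,
\]
\[
\oZ(s,\varphi,f,f')=\int_{H(\rk)\backslash(\GL_n(\A)\times\GL_n(\A)^1)}\varphi(h_1,h_2)f(h_1)f'(h_2)|\det h_1|^s\,\od h_1\,\od h_2.
\]
The second integral is entire in $s$, by \eqref{decay}.

Suppose that $f$ and $f'$ are pure tensors that are spherical at the finite places outside $S$, and that $K_S$ fixes $f$. View $f_\infty$ in $I$, and lift $f_\infty'$ to $I'$. Factor the pairing as $\la f,f'\ra=\la f_\infty,f_\infty'\ra\la f_f,f_f'\ra$.

\begin{prp}\label{unfold}
There is a constant $c_S\in\tk^\times$, depending only on $K_S$, such that
\begin{multline*}
\oZ(s,\varphi,f,f')=c_S\,\omega_\Pi(z)\,\la f_f,f'_f\ra\,\Lambda(s,\varphi_f)\,\frac{\oL^S(\frac n2+s,\Pi\times\Sigma)}{\oL(\frac n2+s,\Pi_\infty\times\Sigma_\infty)}\\
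\times\int_{K_n\times K_n}\ell_{\infty,s}((k_1,k_2).\varphi_\infty)\,f_\infty(k_1)f'_\infty(k_2)\,\od k_1\,\od k_2 .
\end{multline*}
\end{prp}

\begin{proof}
By uniform moderate growth, $\CS((g,1).\varphi)$ is bounded by a fixed power of $|\det g|^{-1}$ times a rapidly decreasing function on $\A^{n\times n}$. Hence all the integrals below converge absolutely when $\mathrm{Re}(s)$ is large.

Insert the Fourier expansion of $\varphi$ along $N$, in which only invertible $\gamma$ occur. The first identity of Lemma \ref{fourier} gives
\[
\oZ(s,\varphi,f,f')=\int_{\GL_n(\A)}\CS((g,1).\varphi)\,\la g.f,f'\ra\,|\det g|^s\,\od g .
\]
By \eqref{cut}, the integrand as a function of $g_S$ is supported on $zK_S$, and it is constant there. The places in $S$ thus contribute $\vol(K_S)\,\omega_\Pi(z)$, with $g_S$ set equal to $z$.

Outside $S$, the matrix coefficient is that of a principal series representation. Up to a constant it equals $\int f(k_2g)f'(k_2)\eta(\det k_2)\,\od k_2$, where $f$ and $f'$ now denote sections, and $k_2$ runs over the maximal compact subgroup of $\GL_n(\A^S)$. Replace $g$ by $k_2^{-1}g$, and note that
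\[
\eta(\det k_2)\,\CS((zk_2^{-1}g,1).\varphi)=\CS((zg,k_2).\varphi).
\]
Write $g=utk_1$, with $\od g=\delta^{-1}(t)\,\od u\,\od t\,\od k_1$. By \eqref{cut} and the second identity of Lemma \ref{fourier},
\[
\vol(U(\rk_S)\cap K_S)\int_{U(\A^S)}\CS((zutk_1,k_2).\varphi)\,\od u=\CZ((ztk_1,k_2).\varphi).
\]
Our product measure on $U(\A)$ differs from the Tamagawa measure by a rational number times a power of $|\mathrm{disc}(\rk)|^{1/2}$, which lies in $\tk^\times$. Integrating over $t$ and using \eqref{ell} and \eqref{Lambda}, we obtain the formula for large $\mathrm{Re}(s)$. It extends to all $s$ by meromorphic continuation.
\end{proof}

\section{Whittaker periods of Speh representations}\label{s5}

For a reductive or parabolic subgroup $R$, put $\CX_R=R(\rk)\backslash R(\A)/K_R^0$. Its cohomology means the direct limit of the cohomology at finite levels. For $\sigma\in\Aut(\C)$, let $t_\sigma\in\widehat\Z^\times$ be the value of the cyclotomic character, so that $\sigma(\psi(x))=\psi(t_\sigma x)$ for $x\in\A_f$. Write ${}^\sigma\Delta$ for the Speh representation attached to ${}^\sigma\Sigma$. Put
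\[
\Omega(\Sigma)=\prod_{i=1}^n\Omega_{\varepsilon_i}(\Sigma),\qquad x(\varphi)=\Omega(\Sigma)^{-1}\,[\omega_\infty\otimes\varphi]\in\oH^q(\CX_G,E)\quad(\varphi\in\Delta_f).
\]

\begin{prp}\label{spehperiod}
For each $\sigma\in\Aut(\C)$ there is a $\sigma$-linear $G(\A_f)$-isomorphism $\Delta_f\to{}^\sigma\Delta_f$, $\varphi\mapsto{}^\sigma\varphi$, such that
\[
\sigma(x(\varphi))=x({}^\sigma\varphi)\qquad\text{and}\qquad\CW_{{}^\sigma\varphi}(l)=c_\sigma\cdot\sigma\big(\CW_\varphi((t_\sigma^{-1},1)\,l)\big).
\]
Here $c_\sigma\in\tk^\times$, and $c_\sigma=1$ if $\sigma$ fixes $\tk$.
\end{prp}

\begin{proof}
Pull back to $\CX_Q$, which is a nilmanifold bundle over $\CX_L$, and project to the Kostant component $\CK$. This defines a map
\[
\mathrm{res}:\oH^q(\CX_G,E)\to\oH^{rn}(\CX_L,\CK).
\]
It commutes with $\Aut(\C)$, and on differential forms it is computed by the constant term (see \cite[Chapters 4 and 6]{HR}). We apply \eqref{Kiso}, and multiply by the rational classes of degree zero attached to the characters $|\det l_i|^{i-n}$. By \eqref{omega}, $\mathrm{res}(x(\varphi))$ becomes the cuspidal class of $\Sigma^{\otimes n}$ with Whittaker coefficient
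\begin{equation}\label{resx}
\Omega(\Sigma)^{-1}\,(\kappa_1\otimes\dots\otimes\kappa_n)\otimes\CW_\varphi .
\end{equation}
The same holds for the other signs. Applying this to all translates of $\varphi$, and using Lemma \ref{lowest}, we see that $\oH^q(\g,K_G^0;\Delta\otimes E)$ injects into $\oH^q(\CX_G,E)$.

We claim that its image contains every class of degree $q$ on which the spherical Hecke algebras at almost all places act as they do on $\Delta$. By \cite[Theorem 18]{F}, \cite{FS} and \cite{JS}, such a class comes from the space of automorphic forms with the cuspidal support of $\Delta$. By \cite[Theorem 14]{F} and \cite{MW1}, this space has a finite filtration with the following constituents. There is one for each decomposition of $\{0,\dots,n-1\}$ into intervals $J_1>\dots>J_m$, of lengths $n_1,\dots,n_m$ say. It is parabolically induced from the Speh representations with cuspidal supports $\{\Sigma|\det|^i\}_{i\in J_k}$, taken in this order, tensored with a symmetric algebra on which the center of the Levi subgroup acts locally unipotently. For $m=1$ the constituent is $\Delta$.

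We compute the cohomology of such a constituent by \cite[III.3.3]{BW}. At each $\iota$, the infinitesimal character of the $k$-th block consists of the numbers $\nu_1^\iota+\frac12+i$ and $\nu_2^\iota-\frac12+i$ with $i\in J_k$. By \eqref{dom}, every number of the first kind exceeds every number of the second kind. The length of the relevant Kostant representative is the number of pairs in which an entry of an earlier block exceeds an entry of a later block. At each $\iota$ this is $3\sum_{k<l}n_kn_l$. By Lemma \ref{lowest}, the $k$-th block has no cohomology below the degree $q_{n_k}$. So the constituent has no cohomology below the degree
\[
3d\sum_{k<l}n_kn_l+\sum_kq_{n_k}=q+2d\sum_{k<l}n_kn_l .
\]
This exceeds $q$ if $m>1$. The claim follows by comparing dimensions at each finite level.

Applying the claim to ${}^\sigma\Delta$, and noting that $\sigma$ preserves signs, we find that $\sigma(x(\varphi))=x({}^\sigma\varphi)$ for a unique ${}^\sigma\varphi\in{}^\sigma\Delta_f$. By the definition of the Whittaker periods, $\sigma$ sends the class with Whittaker coefficient $\Omega_{\varepsilon_i}(\Sigma)^{-1}\kappa_i\otimes W$ to the corresponding class for ${}^\sigma\Sigma$ and the function
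\[
g\mapsto\sigma\big(W(\mathrm{diag}(t_\sigma^{-1},1)g)\big).
\]
Together with \eqref{resx}, this gives the formula for $\CW_{{}^\sigma\varphi}$. The constant $c_\sigma$ comes from the isomorphism \eqref{Kiso}, which is defined over $\tk$.
\end{proof}

\begin{lem}\label{conj}
If $\varphi$ is a test vector of type $1$, then ${}^\sigma\varphi$ is a test vector of type $t_{\sigma,S}$. Moreover $\Lambda({}^\sigma\varphi)=c_\sigma\cdot\sigma(\Lambda(\varphi))$, where the left hand side is formed for ${}^\sigma\Pi$ with the characters $\sigma\circ\tau_v$.
\end{lem}

\begin{proof}
A $\sigma$-linear equivariant map carries $[1_{K_v}]$ to $[1_{t_\sigma K_v}]$. This gives the first assertion. Outside $S$, the function $\CW_\varphi$ is invariant under $T(\CO_v)\times T(\CO_v)$. Hence
\[
\CW_{{}^\sigma\varphi}(t_{\sigma,S}\,t,1)=c_\sigma\cdot\sigma(\CW_\varphi(t,1)),\qquad t\in T(\A_f^S).
\]
The local integrals in \eqref{Lambda} are Laurent series in $\mathrm N(v)^{-s}$. So are the local L-factors, which are the integrals for the spherical vectors. Apart from the factor $c_\sigma$, passing to the conjugate data applies $\sigma$ to all their coefficients.
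\end{proof}

\section{Modular symbols and proof of Theorem \ref{main}}\label{s6}

\subsection{The modular symbol}
Put $\CX^1=\GL_n(\rk)\backslash\GL_n(\A)^1/K_n^0$. At sufficiently small level it is an oriented manifold of dimension $q-1$. Choose cocycles
\[
\alpha_\infty\in\oC^b(\g_n,\R_+^\times K_n^0;\Pi_\infty\otimes V^\vee),\qquad\beta_\infty\in\oC^{q-1-b}(\g_n,\R_+^\times K_n^0;\Pi'_\infty\otimes V'^\vee)
\]
that pair nontrivially, where $\alpha_\infty$ has sign $\varepsilon$ and $\beta_\infty$ is an eigenvector for $\pi_0(\rk_\infty^\times)$. Each is unique up to a scalar. Choose $f_f\in\Pi_f$ and $f_f'\in\Pi'_f$, spherical outside $S$, with $\la f_f,f'_f\ra\neq0$. Take $K_S$ small enough to fix $f_f$.

The differential forms $\alpha=\alpha_\infty\otimes f_f$ and $\beta=\beta_\infty\otimes f_f'$ are closed and rapidly decreasing. They define compactly supported classes on $\CX^1$ \cite{Bo}. By \cite{Clo}, the conjugates of these classes under $\sigma\in\Aut(\C)$ are represented by forms ${}^\sigma\alpha$ and ${}^\sigma\beta$ of the same kind for ${}^\sigma\Pi$. The character $\eta$ defines a class of degree zero, and the Poincar\'e pairing
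\[
\la\alpha,\beta\ra=\int_{\CX^1}\alpha\wedge\beta\cdot\eta
\]
is nonzero and satisfies $\sigma\la\alpha,\beta\ra=\la{}^\sigma\alpha,{}^\sigma\beta\ra$.

For a test vector $\varphi$, let $\omega$ be the form $\Omega(\Sigma)^{-1}\omega_\infty\otimes\varphi$, which represents $x(\varphi)$. Pull it back by the map $(h_1,h_2,t)\mapsto(th_1,h_2)$, and define
\[
\CP(\varphi,\alpha,\beta)=\int_{\CX^1\times\CX^1\times\R_+^\times}p\,\omega\wedge(\alpha\boxtimes\beta).
\]
This converges by \eqref{decay}. Both integrals are taken at a sufficiently small level and multiplied by the volume of the level group, which is rational.

\begin{prp}\label{value}
There is a constant $c\in\tk^\times$, depending only on $K_S$ and the archimedean data, such that for every test vector $\varphi$ of type $z$,
\[
\CP(\varphi,\alpha,\beta)=c\cdot\omega_\Pi(z)\,\Lambda(\varphi)\,\la\alpha,\beta\ra\cdot\frac{\oL^S(\frac n2,\Pi\times\Sigma)}{\Omega(\Sigma)}.
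\]
\end{prp}

\begin{proof}
View $\alpha_\infty$ as a cocycle with values in $I\otimes V^\vee$. By Lemma \ref{ps} and Poincar\'e duality, the class of $\beta_\infty\wedge\od\log|\det|$ lifts to $I'$. The differentials in the complex of $\Pi_\infty'\otimes V'^\vee$ vanish \cite[II.3.1]{BW}. So the cocycle itself lifts, to a cocycle $\widetilde\beta_\infty$ that we may take to be an eigenvector for $\pi_0(\rk_\infty^\times)$. Write
\[
p\,\omega_\infty\wedge(\alpha_\infty\boxtimes\widetilde\beta_\infty)=\xi\cdot(\vol\boxtimes\vol),\qquad\xi\in\Delta_\infty\otimes I\otimes I'.
\]
Up to a nonzero rational constant, $\Omega(\Sigma)\CP(\varphi,\alpha,\beta)$ is the value of $\oZ(0,\cdot)$ on $\xi\otimes\varphi\otimes f_f\otimes f'_f$. We evaluate it by Proposition \ref{unfold}.

The tensor $\xi$ is fixed by $K_n^0\times K_n^0$. The integrand of the archimedean integral in that proposition is left invariant under $K_T\times K_T$, which meets every component of $K_n\times K_n$. So this integrand is constant, and the integral equals its value at the identity. At $s=0$ this value is computed in Theorem \ref{arch}.

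For the same reason, $\la\alpha,\beta\ra$ is a fixed nonzero rational multiple of
\[
\la f_f,f'_f\ra\cdot\frac{\alpha_\infty(1)\wedge\widetilde\beta_\infty(1)}{\vol}.
\]
The proposition follows.
\end{proof}

\subsection{A compact cycle}
The next argument is modeled on Manin's use of closed modular symbols \cite{Man}.

\begin{prp}\label{cycle}
For every test vector $\varphi$ and every $\sigma\in\Aut(\C)$,
\[
\sigma\big(\CP(\varphi,\alpha,\beta)\big)=\CP({}^\sigma\varphi,{}^\sigma\alpha,{}^\sigma\beta).
\]
\end{prp}

\begin{proof}
Fix $v\in S$. Choose compact open subgroups $N_0\subset N(\rk_v)$ and $\bar N_0\subset\bar N(\rk_{v_0})$ so large that their averaging operators $\mathsf e$ and $\bar{\mathsf e}$ kill $\varphi$. They then kill ${}^\sigma\varphi$ as well. They commute, because $v\neq v_0$. We work at a small level that fixes $\varphi$ and is normalized by $N_0\bar N_0$. Then $\mathsf e$ and $\bar{\mathsf e}$ act on the singular chains of $\CX_G$ as finite averages.

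Let $C$ be a compact smooth singular cycle of dimension $q-1$ in $\CX^1\times\CX^1$ that is Poincar\'e dual to $\alpha\boxtimes\beta$. By the transpose of $p$, we regard it as having coefficients in $E^\vee$.

Every class in $\oH^*(\CX_P,E)$ is represented by a form that is left invariant under $N(\A)$. So $N_0$ acts trivially on this cohomology, and hence on the dual homology. The same holds for $\bar P$ and $\bar N_0$. There are thus compact chains $D$ in $\CX_P$ and $\bar D$ in $\CX_{\bar P}$ with
\[
\partial D=(1-\mathsf e)C,\qquad\partial\bar D=(1-\bar{\mathsf e})C.
\]
Use a subscript $t$ for right translation by $(t,1)$. For $Y\geq1$, let $\Gamma_Y$ be the chain swept out by the $C_t$ with $Y^{-1}\leq t\leq Y$, oriented so that $\partial\Gamma_Y=C_Y-C_{1/Y}$. In $\CX_G$ put
\[
Z_Y=(1-\mathsf e)(1-\bar{\mathsf e})\big(\Gamma_Y-D_Y+\bar D_{1/Y}\big).
\]
Its boundary is $(1-\mathsf e)(1-\bar{\mathsf e})(\mathsf e\,C_Y-\bar{\mathsf e}\,C_{1/Y})=0$. So $Z_Y$ is a compact cycle, and its homology class does not depend on $Y$. Since $\mathsf e$ and $\bar{\mathsf e}$ kill $\omega$,
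\[
\la x(\varphi),Z_Y\ra=\int_{\Gamma_Y}\omega-\int_{D_Y}\omega+\int_{\bar D_{1/Y}}\omega .
\]

As $Y\to\infty$, the last two terms tend to zero. Indeed, the volumes and the coefficients of these chains grow at most polynomially, while $\omega$ decreases rapidly on them. By \cite{Bo}, the currents $C$ and $\alpha\boxtimes\beta$ differ by the differential of the sum of a compactly supported current and a rapidly decreasing form. Hence Stokes' theorem and \eqref{decay} show that the first term tends to $\CP(\varphi,\alpha,\beta)$, up to a nonzero rational factor that depends only on the level and the degrees.

Thus $\CP(\varphi,\alpha,\beta)$ is this rational multiple of $\la x(\varphi),Z_1\ra$. Applying $\sigma$ to the coefficients of $C$, $D$ and $\bar D$ produces chains that serve the same purpose for ${}^\sigma\alpha$ and ${}^\sigma\beta$. The proposition now follows from the equality $\sigma(x(\varphi))=x({}^\sigma\varphi)$.
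\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{test}, we may shrink $K_S$ and choose a test vector $\varphi$ of type $1$ with $\Lambda(\varphi)\neq0$. Evaluate both sides of Proposition \ref{cycle} by Proposition \ref{value}. By Lemma \ref{conj} and the equivariance of the Poincar\'e pairing, the nonzero number $\sigma(\Lambda(\varphi)\la\alpha,\beta\ra)$ cancels. We obtain
\[
\sigma\left(\frac{\oL^S(\frac n2,\Pi\times\Sigma)}{\Omega(\Sigma)}\right)=\frac{c_\sigma\,c'}{\sigma(c)}\cdot{}^\sigma\omega_\Pi(t_{\sigma,S})\cdot\frac{\oL^S(\frac n2,{}^\sigma\Pi\times{}^\sigma\Sigma)}{\Omega({}^\sigma\Sigma)},
\]
where $c'$ is the constant of Proposition \ref{value} for the conjugate data. Since $\omega_\Pi$ is unramified outside $S$, a change of variable in the Gauss sum gives
\[
\sigma(\CG(\omega_\Pi))={}^\sigma\omega_\Pi(t_{\sigma,S})\cdot\CG({}^\sigma\omega_\Pi).
\]
Hence \eqref{recip} holds up to the factor $c_\sigma c'/\sigma(c)\in\tk^\times$.

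If $\sigma$ fixes $\tk$, then the archimedean data do not change. In this case $c'=c=\sigma(c)$ and $c_\sigma=1$, so \eqref{recip} holds exactly. Applying it to the automorphisms that fix $\tk\,\Q(\Pi)\,\Q(\Sigma)$ shows that $\CL(\Pi,\Sigma,j)$ lies in this field. \qed

\begin{thebibliography}{MW2}

\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 441--472.

\bibitem[B]{B} D. Blasius, \emph{Period relations and critical values of L-functions}, Pacific J. Math. 181 (1997), 53--83.

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981, 21--55.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

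\bibitem[CFK]{CFK} Y. Cai, S. Friedberg and E. Kaplan, \emph{The generalized doubling method: local theory}, Geom. Funct. Anal. 32 (2022).

\bibitem[C]{C} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin-Selberg L-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

\bibitem[Clo]{Clo} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and L-functions I, Academic Press, 1990, 77--159.

\bibitem[D]{D} P. Deligne, \emph{Valeurs de fonctions L et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 313--346.

\bibitem[F]{F} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 181--279.

\bibitem[FS]{FS} J. Franke and J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998), 765--790.

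\bibitem[FM]{FM} M. Furusawa and K. Morimoto, \emph{On special values of certain L-functions}, I and II, Amer. J. Math. 136 (2014) and 138 (2016).

\bibitem[G]{G} D. Ginzburg, \emph{Tensor product L-functions on metaplectic covering groups of $\GL_r$}, preprint, 2019.

\bibitem[GHL]{GHL} H. Grobner, M. Harris and J. Lin, \emph{Deligne's conjecture for automorphic motives over CM-fields}, arXiv:1802.02958.

\bibitem[HR]{HR} G. Harder and A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin-Selberg L-functions}, Ann. of Math. Studies 203, Princeton Univ. Press, 2020.

\bibitem[Hi]{Hi} H. Hida, \emph{On the critical values of L-functions of $\GL(2)$ and $\GL(2)\times\GL(2)$}, Duke Math. J. 74 (1994), 431--529.

\bibitem[I]{I} N. Ito, \emph{On branching laws of Speh representations}, arXiv:2110.14145.

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations}, I and II, Amer. J. Math. 103 (1981), 499--558 and 777--815.

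\bibitem[K]{K} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel-Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem[LM]{LM} E. Lapid and Z. Mao, \emph{Local Rankin-Selberg integrals for Speh representations}, Compos. Math. 156 (2020), 908--945.

\bibitem[LLS]{LLS} J.-S. Li, D. Liu and B. Sun, \emph{Period relations for Rankin-Selberg convolutions for $\GL(n)\times\GL(n-1)$}, arXiv preprint, 2021.

\bibitem[LR]{LR} D. Loeffler and \'O. Rivero, \emph{Algebraicity of L-values for $\mathrm{GSp}_4\times\GL_2$ and $\mathrm{GSp}_4\times\GL_2\times\GL_2$}, arXiv:2303.16114.

\bibitem[Man]{Man} Yu. I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972), 19--66.

\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

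\bibitem[RS]{RS} J. Rohlfs and B. Speh, \emph{Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes}, in On certain L-functions, Clay Math. Proc. 13, Amer. Math. Soc., 2011.

\bibitem[Sh1]{Sh1} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976), 783--804.

\bibitem[Sh2]{Sh2} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977), 211--221.

\bibitem[V]{V} D. Vogan, \emph{Representations of real reductive Lie groups}, Progr. Math. 15, Birkh\"auser, 1981.

\bibitem[Y]{Y} H. Yoshida, \emph{Motives and Siegel modular forms}, Amer. J. Math. 123 (2001), 1171--1197.

\end{thebibliography}

\end{document}
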